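# Coherators are strict test categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ara proved that the theory $\widetilde\Theta$ of strict ∞-groupoids is a strict test category, as a step towards the conjecture that every Grothendieck coherator is a test category. We prove this conjecture. More generally, we determine which contractible globular extensions are test categories, and we show that the theory of every contractible globular operad is a strict test category. We also identify the resulting weak equivalences between weak ∞-groupoids. As consequences, we obtain the homotopy hypothesis for Batanin–Leinster ω-groupoids and a proper Quillen model structure on Grothendieck ∞-groupoids.

## 1. Introduction

### Terminology

Let $\mathbb G$ be the globe category, with cosource and cotarget maps $\sigma,\tau$. Let $D_n$ be the representable globular set and $\partial D_n$ its boundary, with $\partial D_0=\varnothing$. A map of globular sets is a *trivial fibration* if it has the right lifting property for all $\partial D_n\to D_n$. A *scheme* is a globular pasting scheme, that is, a globular sum of discs. Schemes and globular maps form the category $\Theta_0$.

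A *globular extension* is a category $A$ under $\mathbb G$ in which globular sums exist. A *globular functor* is a functor under $\mathbb G$ preserving these sums. A *model* of $A$ is a presheaf $X$ sending them to limits, and $\underline X$ denotes its underlying globular set. We identify $a\in A$ with the model it represents. We call $A$

- *contractible* if $\underline a\to1$ is a trivial fibration for every $a\in A$;
- *separated* if $\sigma x\ne\tau y$ in $A(D_0,D_1)$ for all $x,y\in A(D_0,D_0)$.

A *globular theory* is a globular extension $C$ with a bijective-on-objects globular functor $\Theta_0\to C$. It is *cellular* if it is the colimit of a sequence $\Theta_0=C_0\to C_1\to\cdots$ in which each step freely adjoins fillers $D_n\to S$ for a set of parallel pairs $D_{n-1}\rightrightarrows S$. A *coherator* is a contractible cellular theory [Ma10, Bo]. Its models are *Grothendieck ∞-groupoids*. Ara and Henry allow only fillers with $\dim S\le n$ [Ar13a, He]. Their coherators are coherators in our sense, because their globular sums are contractible ([La]; see also [OAI, §3]).

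Let $T$ be the strict ω-category monad on globular sets. An *operad* is a monad $P$ with a cartesian monad morphism $P\to T$. It is *contractible* if all the maps $PG\to TG$ are trivial fibrations. The free $P$-algebras on schemes form a globular theory $\Theta_P$, whose models are the $P$-algebras [Be02, Theorem 1.17]. Joyal's category is $\Theta=\Theta_T$.

In a contractible operad, choose lifts $g*f$ and $1_a$, with the usual sources and targets, of the strict codimension-one compositions and identities. An algebra $X$ is a *groupoid* if for every cell $f:a\to b$ of positive dimension there are cells $g:b\to a$, $g*f\to1_a$ and $f*g\to1_b$. Write $X(x,y)$ for the globular set of cells between two 0-cells, and $\pi_0X$ for the set of components. For a groupoid, put
$$\pi_1(X,x)=\pi_0X(x,x),\qquad \pi_n(X,x)=\pi_{n-1}(X(x,x),1_x).$$
The same formulas define the usual homotopy groups of a model of a contractible globular extension. A *weak equivalence of groupoids* is a morphism that is bijective on $\pi_0$ and on all $\pi_n$.

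For a small category $A$, let $BA$ be its nerve, or the realization of its nerve. For a presheaf $X$ on $A$, put $BX=B(A/X)$. Weak equivalences of categories and of presheaves are those detected by $B$. A category or presheaf is *aspherical* if $B$ sends it to a contractible space. A functor $A\to A'$ is *aspherical* if all its comma categories $A/b$ are.

### Previous results

Cisinski and Maltsiniotis proved that $\Theta$ is a strict test category [CM]. Ara proved the same for $\widetilde\Theta$ and for several variants with strict associativity and exchange, and he showed that $\Theta\to\widetilde\Theta$ is aspherical [Ar12]. His motivation was Maltsiniotis's programme [Ma07], which begins with the conjecture that every coherator is a test category. To my knowledge, this was not known for any coherator.

The goal of that programme, the homotopy hypothesis, has since been reached by another route. Henry reduced it to a pushout conjecture [He], and Henry and Lanari settled dimension three [HL]. A preprint of OpenAI from September 2026 [OAI] proves the pushout conjecture for cellular groupoids over Ara–Henry coherators. It deduces a left *semi*-model structure equivalent to spaces.

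For operads, Berger [Be02] and Cisinski [Ci07] studied simplicial presheaves on $\Theta_P$. Towards Batanin's homotopy hypothesis [Ba], Cisinski proved that the fundamental ω-groupoid functor is faithful and conservative on homotopy categories.

### Results

**Theorem A.** *Let $v:A\to A'$ be a globular functor between small globular extensions such that $\underline a\to\underline{va}$ is a trivial fibration for every $a\in A$. Suppose that there is an aspherical globular functor $\Theta\to A'$. Then $v$ is aspherical and $A$ is totally aspherical. If $A$ is separated, it is a strict test category.*

**Corollary A′.**

1. *A small contractible globular extension is a strict test category if and only if it is separated. Otherwise it is not even a weak test category. Every globular functor between small contractible globular extensions is aspherical.*
2. *Every coherator $C$ is a strict test category, and every globular functor $C\to\widetilde\Theta$ is aspherical.*
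3. *For every contractible operad $P$, the category $\Theta_P$ is a strict test category and $\Theta_P\to\Theta$ is aspherical.*

Since $\widetilde\Theta$ is separated and contractible [Ar13b], Ara's main theorem is a special case of (1). The functors in (2) and (3) induce Quillen equivalences of presheaf categories, by [Ci06, Proposition 4.2.24].

**Theorem B.** *Let $X$ be a groupoid over a contractible operad, or a model of a small contractible globular extension. There are natural isomorphisms $\pi_0X\cong\pi_0BX$ and $\pi_n(X,x)\cong\pi_n(BX,x)$. Hence a morphism of such objects is a weak equivalence of groupoids if and only if it is a weak equivalence of presheaves.*

A cellular theory $C$ admits a globular functor $\rho:C\to\mathrm{Top}$ sending the discs to the standard balls. Indeed, globular sums of balls are contractible, so the required fillers exist at each stage. Any such $\rho$ extends to an adjunction $\rho:\mathrm{Mod}(C)\rightleftarrows\mathrm{Top}:\Pi$.

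**Theorem C.**

1. *Let $C$ be a coherator, or a cellular theory of the form $\Theta_P$ with $P$ contractible. Then $\Pi$ and $B$ induce inverse equivalences between the homotopy categories of spaces and of groupoids over $C$.*
2. *For every coherator $C$, the category $\mathrm{Mod}(C)$ has a proper combinatorial Quillen model structure with the above weak equivalences. Its generating cofibrations and trivial cofibrations are the free maps on $\partial D_n\to D_n$ and on $\sigma:D_n\to D_{n+1}$, respectively. The adjunction $(\rho,\Pi)$ is a Quillen equivalence.*

The theory of Leinster's initial operad with contraction [Le] is cellular ([Ar10, §6.7] together with [Bo]). So C(1) proves Batanin's homotopy hypothesis for that operad.

For Ara–Henry coherators, the equivalence with spaces is due to [OAI]; our proof is different and does not use it. The new parts of Theorem C are the operadic case, the removal of the dimension restriction on coherators, and the passage from a semi-model structure to a proper model structure.

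The central step is Theorem 3.1, which strictifies the operations one dimension at a time. Theorem A follows from it in §4. Sections 5–7 prove Theorems B and C.

## 2. Preliminaries

We use the following standard facts; see [Ma05]. Homotopy colimits are given by the Bousfield–Kan formula.

**(H1)** For $u:A\to A'$ one has $BA\simeq\operatorname{hocolim}_{b}B(A/b)$ over $BA'$. So $Bu$ is $m$-connected if all $B(A/b)$ are $(m-1)$-connected. In particular, aspherical functors are weak equivalences (Quillen's Theorem A). Dually, $u$ is a weak equivalence if all the categories $b\backslash A$ are aspherical.

We use two consequences. If $u$ is aspherical, then $A/u^*X\to A'/X$ is a weak equivalence for every presheaf $X$. A map of presheaves $X\to Y$ is a weak equivalence if $X\times_Ya$ is aspherical for every map $a\to Y$ from a representable.

**(H2)** A category is *totally aspherical* if all finite products of representables, including the empty product, are aspherical. By (H1), every projection $a\times X\to X$ is then a weak equivalence, and finite products of aspherical presheaves are aspherical. A totally aspherical category is a strict test category if some aspherical presheaf has two global points with empty equalizer [Ma05, Proposition 1.6.8]. The category $\Theta$ is totally aspherical [CM].

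**Lemma 2.1.** *Let $A$ be a separated, totally aspherical globular extension with $A(D_0,a)\neq\varnothing$ for all $a$. Then the presheaf $I(a)=\{0,1\}^{A(D_0,a)}$ is aspherical, and $A$ is a strict test category.*

*Proof.* Let $\chi\in I(D_1)$ be the characteristic function of $\tau\circ A(D_0,D_0)$. Then $\sigma^*\chi=0$ and $\tau^*\chi=1$. Define $H:D_1\times I\to I$ by $H(f,s)=(f^*\chi)\cdot s$.

The maps $\sigma\times I$ and $\tau\times I$ are weak equivalences, by (H2) and two-out-of-three. The composite $H\circ(\tau\times I)$ is the projection, so $H$ is a weak equivalence. Hence so is $H\circ(\sigma\times I)$. This last map factors through the terminal presheaf, so $I$ is aspherical. The constant functions $0$ and $1$ are global points of $I$ with empty equalizer. ∎

Let $C$ be a globular theory, with free model functor $F$. Call a functor $W:\mathrm{Mod}(C)\to\mathrm{sSet}$ *familial* if in each simplicial degree it is a coproduct of functors $X\mapsto X(U)$, with $U$ a scheme. Familial functors preserve filtered colimits and monomorphisms.

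**Lemma 2.2.** *If $W$ is familial, then $\operatorname{hocolim}_{(S,s)\in C/X}W(FS)\to WX$ is a weak equivalence.*

*Proof.* By the diagonal lemma for bisimplicial sets, it suffices to treat $WX=X(U)$. The left side is then the disjoint union, over $x\in X(U)$, of the nerves of the categories of factorizations $FU\to FS\to X$ of $x$. Each of these has an initial object. ∎

Next we recall the structure of schemes [Be02, Be07, We]. For globular sets $G_1,\dots,G_k$, let $[k](G_1,\dots,G_k)$ have vertices $0,\dots,k$, hom $G_c$ from $c-1$ to $c$, and all other homs empty. Schemes are generated by this operation, starting from the case $k=0$, which gives $D_0$.

For strict ω-categories $L_1,\dots,L_k$, let $[k]\{L_1,\dots,L_k\}$ be the strict ω-category with objects $0,\dots,k$ whose hom from $a$ to $b$ is $\prod_{a<c\le b}L_c$ if $a\le b$, and is empty otherwise.

**(S1)** $T([k](G_1,\dots,G_k))=[k]\{TG_1,\dots,TG_k\}$.

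**(S2)** Let $U,S$ be schemes and $f:U\to TS$ a globular map. Among the factorizations $U\to TV\xrightarrow{Tj}TS$ of $f$ with $j$ in $\Theta_0$, there is an initial one, and it has $\dim V\le\dim U$. This is the generic–free factorization in $\Theta$.

Finally, put $|G|=B(\mathbb G/G)$ for a globular set $G$. This functor preserves colimits and monomorphisms. The space $|G|$ is a CW complex with one $n$-ball for each $n$-cell of $G$, and it is contractible when $G$ is a scheme.

## 3. The comparison theorem

Fix a contractible operad $P$. Strict ω-categories are $P$-algebras by restriction.

**Theorem 3.1.** *Let $X\to Z$ be a morphism of $P$-algebras that is a trivial fibration, with $Z$ a strict ω-category. Then $\Theta_P/X\to\Theta/Z$ is a weak equivalence.*

The induction below is modelled on the usual coskeleton induction for hypercoverings.

### Intermediate theories

Write $G_{\le m}$ for the cells of $G$ of dimension at most $m$. Since $PG=P1\times_{T1}TG$, the truncation $(PG)_{\le m}$ depends only on $G_{\le m}$. So $P$ induces a monad $P_m$ on globular sets of dimension at most $m$.

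For $m\ge-1$, define a category $\mathcal E_m$ as follows. An object $E=(Y,Z)$ consists of a $P_m$-algebra $Y$, a strict ω-category $Z$, and a morphism of $P_m$-algebras $Y\to Z_{\le m}$. Morphisms are compatible pairs of morphisms. Limits are computed componentwise, and truncating $Y$ gives a limit-preserving functor $t:\mathcal E_m\to\mathcal E_{m-1}$.

For a scheme $S$, put $F_mS=((PS)_{\le m},TS)$. A morphism $F_mS\to(Y,Z)$ is
$$\text{a globular map }S\to Z\text{ together with a lift }S_{\le m}\to Y\text{ of its truncation.}\tag{1}$$
Let $\mathcal A_m$ be the full subcategory on the objects $F_mS$. Then $tF_m=F_{m-1}$ and $\mathcal A_{-1}=\Theta$. Each $E\in\mathcal E_m$ defines a presheaf $NE$ on $\mathcal A_m$. We call $E$ aspherical if $NE$ is.

### Inserting strict ω-categories into the $m$-cells

Fix $m\ge0$ and a scheme $R$ of dimension at most $m$. Let $K=(K_i)$ be a family of strict ω-categories indexed by the set $R_m$ of $m$-cells of $R$. We define a strict ω-category $R\{K\}$ by recursion on $m$, following Berger's wreath construction [Be07].

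If $m=0$, the family has one member, and $R\{K\}$ is that member. If $m>0$, write $R=[k](R^1,\dots,R^k)$ and put
$$R\{K\}=[k]\{R^1\{K\},\dots,R^k\{K\}\},$$
where each $R^c$ receives the subfamily indexed by its $(m-1)$-cells. The same recursion with $[k](-)$ defines a globular set $R[G]$ for a family $G$ of globular sets. As $R$ varies, the globular sets $R[V]$ with $V$ a family of schemes are exactly the schemes.

The following properties hold, naturally in the families.

**(W1)** $R\{TG\}=T(R[G])$. In particular $R\{1\}=TR$.

**(W2)** $R\{K\}_{\le m}=T(R[K_0])_{\le m}$, where $K_0$ is the family of sets of objects.

**(W3)** If the maps $K_i'\to K_i$ have unique lifts against $\partial D_n\to D_n$ for all $n>0$, then $R\{K'\}\to R\{K\}$ has unique lifts for all $n>m$.

**(W4)** Let $U$ be a scheme and $\psi:U\to TR$ a globular map. There are a subset $H\subseteq R_m$ and schemes $U_i$, for $i\in H$, such that lifts of $\psi$ along $R\{K\}\to TR$ correspond to elements of $\prod_{i\in H}\operatorname{Hom}(U_i,K_i)$.

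All four are clear for $m=0$ and follow by induction. For (W1)–(W3), use (S1) and the description of homs as products. For (W4), write $U=[l](U^1,\dots,U^l)$. A map $U\to[k]\{L_1,\dots,L_k\}$ consists of a monotone map $\phi:[l]\to[k]$ and maps $U^j\to L_c$ for $\phi(j-1)<c\le\phi(j)$. Each $c$ occurs for at most one $j$, so the inductive hypothesis applies separately to each $R^c$ that occurs.

Using (W2), define an object of $\mathcal E_m$, functorially in $K$, by
$$R\langle K\rangle=(P_m(R[K_0]),\,R\{K\}).$$
By (W1), $R\langle TV\rangle=F_m(R[V])$ for every family of schemes $V$.

**Lemma 3.2.** *If every category $\Theta/K_i$ is aspherical, then $R\langle K\rangle$ is aspherical.*

*Proof.* Since $P\to T$ is cartesian,
$$P_m(R[K_0])=P_mR\times_{(TR)_{\le m}}R\{K\}_{\le m}.$$
So, by (1), a map $F_mU\to R\langle K\rangle$ is a map $w:F_mU\to F_mR$ together with a lift to $R\{K\}$ of its component $U\to TR$. By (W4),
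$$\mathcal E_m(F_mU,R\langle K\rangle)\cong\coprod_{w}\ \prod_{i\in H_w}\operatorname{Hom}(U_{w,i},K_i),\tag{2}$$
naturally in $K$.

Applying $R\langle-\rangle$ gives a functor
$$\Phi:\prod_{i\in R_m}\Theta/K_i\longrightarrow\mathcal A_m/R\langle K\rangle .$$
Let $y$ be an object of the target, corresponding under (2) to $(w,(y_i))$. Apply (2) also to the families $TV$. Naturality gives
$$y\backslash\Phi\ \cong\ \prod_{i\in H_w}y_i\backslash(\Theta/K_i)\ \times\prod_{i\notin H_w}\Theta/K_i .$$
The factors of the first kind have initial objects, and the others are aspherical by hypothesis. So $\Phi$ is a weak equivalence by (H1). Its source is aspherical, which proves the lemma. ∎

### Removing one dimension

**Lemma 3.3.** *Let $f,g:E\to E'$ be morphisms of $\mathcal E_m$ with $tf=tg$. Then the two induced maps $B(\mathcal A_m/E)\to B(\mathcal A_m/E')$ are homotopic.*

*Proof.* For a scheme $S$, let $S^\sharp$ be $S_{\le m}$ with each $m$-cell replaced by two parallel copies. Put $\operatorname{Cyl}S=(P_mS^\sharp,TS)$, with structure map induced by the fold $S^\sharp\to S$.

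A morphism $\operatorname{Cyl}S\to E'$ is the same as a pair of morphisms $x_0,x_1:F_mS\to E'$ with $tx_0=tx_1$. Denote it by $[x_0,x_1]$. By Yoneda, $\operatorname{Cyl}$ is therefore a functor $\mathcal A_m\to\mathcal E_m$, with natural maps $e_0,e_1:F_mS\to\operatorname{Cyl}S$.

We claim that $\operatorname{Cyl}S$ is aspherical. Write $S=R[V]$ with $\dim R\le m$. Let $I$ be the contractible 1-groupoid with two objects, and put $K_i=TV_i\times I$. The $\Theta$-nerve of $I$ is the presheaf of Lemma 2.1, so $\Theta/K_i$ is aspherical by (H2).

We have $S^\sharp=R[K_0]$. The projections $K_i\to TV_i$ thus give a morphism $R\langle K\rangle\to\operatorname{Cyl}S$ that is the identity on first components. They also satisfy the hypothesis of (W3). Given $F_mU\to\operatorname{Cyl}S$, its first component determines a lift of $U\to TS$ to $R\{K\}$ on $U_{\le m}$, and by (W3) this lift extends uniquely to $U$. Hence $NR\langle K\rangle\cong N\operatorname{Cyl}S$, and Lemma 3.2 proves the claim.

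Let $\mathcal B$ be the Grothendieck construction of the functor $(S,x)\mapsto\mathcal A_m/\operatorname{Cyl}S$ on $\mathcal A_m/E$. Its objects are pairs
$$(x:F_mS\to E,\ \ y:F_mU\to\operatorname{Cyl}S).$$
The projection $\mathcal B\to\mathcal A_m/E$ is an opfibration with aspherical fibres, hence a weak equivalence. Its two sections $x\mapsto(x,e_0)$ and $x\mapsto(x,e_1)$ are therefore homotopic. Their composites with the functor
$$\mathcal B\to\mathcal A_m/E',\qquad(x,y)\mapsto[fx,gx]\circ y,$$
are the functors induced by $f$ and $g$. ∎

**Lemma 3.4.** *Let $m\geq0$ and $E=(Y,Z)\in\mathcal E_m$. If $Y\to Z_{\le m}$ has the right lifting property for $\partial D_m\to D_m$, then $\mathcal A_m/E\to\mathcal A_{m-1}/tE$ is a weak equivalence.*

*Proof.* We first show that $\gamma:NE\to t^*N(tE)$ is a weak equivalence of presheaves on $\mathcal A_m$. It is surjective, by (1) and the lifting property.

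Let $Y^{(2)}\subseteq Y\times Y$ be the diagonal in dimensions below $m$, and in dimension $m$ the set of parallel pairs with the same image in $Z$. This is a subalgebra, because the two maps $P_mY^{(2)}\to Y$ agree below dimension $m$ and agree after mapping to $Z$. The object $E^{(2)}=(Y^{(2)},Z)$ represents pairs of morphisms into $E$ with the same image under $t$. The functor $t$ inverts both projections $E^{(2)}\to E$.

Take an element of $t^*N(tE)$ over $S$ and lift it to $x:F_mS\to E$. The pullback of $\gamma$ along this element has domain $NE'$, where
$$E'=F_mS\times_EE^{(2)}.$$
The projection $q:E'\to F_mS$ has a section $s$ given by the diagonal, and $tq$ is invertible. Thus $t(sq)$ is the identity. By Lemma 3.3, the identity of $B(\mathcal A_m/E')$ factors up to homotopy through the contractible space $B(\mathcal A_m/F_mS)$. So $E'$ is aspherical, and $\gamma$ is a weak equivalence by (H1).

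Since $P$ is contractible, this conclusion applies to each $F_mS$ in place of $E$. It then says that $t:\mathcal A_m\to\mathcal A_{m-1}$ is aspherical. Hence both functors
$$\mathcal A_m/E\to\mathcal A_m/t^*N(tE)\to\mathcal A_{m-1}/tE$$
are weak equivalences. ∎

### Passing to the limit

A superscript $\le m$ denotes the full subcategory on schemes of dimension at most $m$.

**Lemma 3.5.** *For every scheme $S$, the space $B(\Theta_P^{\le m}/PS)$ is $(m-1)$-connected.*

*Proof.* Consider the functors
$$\mathbb G/S_{\le m}\longrightarrow\Theta_0^{\le m}/S\longrightarrow\Theta_P^{\le m}/PS .$$
The first is aspherical, since its comma categories are the $\mathbb G/V$ with $V$ a scheme.

For $j:V\to S$ we have $PV=PS\times_{TS}TV$. So factoring $U\to PS$ through $Pj$ is the same as factoring $U\to TS$ through $Tj$. By (S2), the second functor has a left adjoint.

The space in question is therefore equivalent to $|S_{\le m}|$, the $m$-skeleton of a contractible CW complex. ∎

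*Proof of Theorem 3.1.* Put $E_m=(X_{\le m},Z)$. The restriction of our functor to $\Theta_P^{\le m}/X$ factors as
$$\Theta_P^{\le m}/X\to\mathcal A_m/E_m\to\mathcal A_{m-1}/E_{m-1}\to\cdots\to\mathcal A_{-1}/E_{-1}=\Theta/Z .$$
All arrows but the first are weak equivalences by Lemma 3.4.

If $\dim U\le m$, then by (1) a map $F_mU\to(Y,Z')$ is just a globular map $U\to Y$. So the comma category of the first arrow over $(S,x)$ is $\Theta_P^{\le m}/PS$. By Lemma 3.5 and (H1), the composite is $m$-connected. The theorem follows, since $\Theta_P/X$ is the increasing union of the categories $\Theta_P^{\le m}/X$. ∎

## 4. Proof of Theorem A and Corollary A′

We use Batanin's coendomorphism operad $\operatorname{Coend}(A)$ of a globular extension ([Ba, Proposition 7.2]; see also [BG]).

An $n$-cell of $T1$ determines a scheme $S_n$ and its iterated boundaries $S_0\rightrightarrows\cdots\rightrightarrows S_n$, with maps $\sigma,\tau$. An operation of this shape is a family of morphisms $\theta_k^\pm:D_k\to S_k$ in $A$, for $0\le k\le n$, such that
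$$\theta_n^-=\theta_n^+,\qquad\theta_k^\pm\sigma=\sigma\theta_{k-1}^-,\qquad\theta_k^\pm\tau=\tau\theta_{k-1}^+ .$$
Composition is by substitution. The operad acts naturally on $\underline X$ for every model $X$, with $\theta$ acting by $X(\theta_n^\pm)$. Globular functors induce morphisms of these operads.

*Proof of Theorem A.* An operation of a given shape with prescribed boundary is exactly a filler of a prescribed map $\partial D_n\to\underline{S_n}$. For $n>0$, this map is the parallel pair $(\sigma\theta^-_{n-1},\tau\theta^+_{n-1})$. So the hypothesis on $v$ implies that $\operatorname{Coend}(A)\to\operatorname{Coend}(A')$ is a trivial fibration on globular sets of operations.

Let $i:\Theta\to A'$ be the given aspherical functor. The images under $i$ of the strict composites define an operad morphism $T\to\operatorname{Coend}(A')$. It makes $\underline b$, for $b\in A'$, a strict ω-category with $\Theta$-nerve $i^*b$. In particular, $\Theta/\underline b$ is aspherical. Put
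$$P=T\times_{\operatorname{Coend}(A')}\operatorname{Coend}(A).$$
This is a contractible operad acting naturally on the models of $A$. The bijections $A(S,a)\cong\operatorname{Alg}_P(PS,\underline a)$ define a functor $u:\Theta_P\to A$. For every model $X$, the presheaf $u^*X$ is the nerve of the $P$-algebra $\underline X$.

For $a_1,\dots,a_r\in A$ with $r\ge0$, the map $\prod\underline{a_j}\to\prod\underline{va_j}$ is a trivial fibration of $P$-algebras with strict target. By Theorem 3.1 and (H2) for $\Theta$, the presheaf $u^*(a_1\times\dots\times a_r)$ is aspherical.

The case $r=1$ says that $u$ is aspherical. Therefore
$$\Theta_P/\underline X\to A/X\ \text{ is a weak equivalence for every model }X.\tag{3}$$
The general case now says that $A$ is totally aspherical.

For $b\in A'$, apply (3) to $v^*b$ and Theorem 3.1 to the identity of $\underline b$. This gives weak equivalences $A/b\leftarrow\Theta_P/\underline b\to\Theta/\underline b$, so $v$ is aspherical.

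Finally, each $\Theta_P/\underline a$ is nonempty, so $A(D_0,a)\ne\varnothing$. Lemma 2.1 gives the last assertion. ∎

*Proof of Corollary A′.* (1) Apply Theorem A with $A'$ the terminal category. This shows that a separated contractible $A$ is a strict test category.

By (3) and Theorem 3.1, a model $X$ of $A$ is aspherical whenever $\underline X\to1$ is a trivial fibration. If $w$ is a globular functor from $A$ to a contractible extension, this applies to every $w^*b$. So $w$ is aspherical.

Now suppose that $\sigma x=\tau y$ for some $x,y:D_0\to D_0$. Any two maps $p,q:D_0\to a$ are the ends of a map $D_1\to a$, so $px=qy$. Thus $z_a=px$ is independent of $p$, and is natural in $a$. For any presheaf $X$, the endofunctor $(a,s)\mapsto(D_0,z_a^*s)$ of $A/X$ is constant on each component, and $z$ is a natural transformation from it to the identity. So every component of $BX$ is contractible, and $A$ is not a weak test category.

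(2) A coherator is separated, because $\rho$ sends $\sigma x$ and $\tau y$ to different ends of the interval. Apply (1).

(3) Apply Theorem A to $\Theta_P\to\Theta$. The category $\Theta_P$ is separated because $\Theta$ is. ∎

## 5. Loop spaces and the proof of Theorem B

Let $P$ be a contractible operad. The functor $(X,x,y)\mapsto X(x,y)$, from $P$-algebras with two marked vertices to globular sets, has a left adjoint. The resulting monad is
$$(\Omega P)G=P([1](G))(0,1),$$
and it acts on every $X(x,y)$; compare [CF]. By (S1), $\Omega T=T$. Taking homs preserves pullbacks and trivial fibrations, so $\Omega P$ is a contractible operad. We write $BX(x,y)$ for $B(\Theta_{\Omega P}/X(x,y))$. If $X$ is a groupoid, so is $X(x,y)$.

**Proposition 5.1.** *For every $P$-algebra $X$, one has $\pi_0BX\cong\pi_0X$. If $X$ is a groupoid, then $BX(x,y)$ is weakly equivalent to the space of paths from $x$ to $y$ in $BX$, naturally in $(X,x,y)$.*

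*Proof.* We construct a Segal space with realization $BX$ and mapping spaces $BX(x,y)$.

Let $S=[k](S^1,\dots,S^k)$ be a scheme. Let $O(S)$ be the set $(PS)_0$, preordered by the existence of a 1-cell. It is functorial on $\Theta_P$. Since $PS\to TS$ is a trivial fibration, $O(S)$ is equivalent to the ordered set $[k]$.

For $a,b\in O(S)$ with images $\bar a,\bar b\in[k]$, the map $PS(a,b)\to TS(\bar a,\bar b)$ is a trivial fibration of $\Omega P$-algebras. Its target is $\prod_{\bar a<c\le\bar b}TS^c$ if $a\le b$, and is empty otherwise. By Theorem 3.1 and (H2),
$$B(PS)(a,b)\text{ is contractible if }a\le b,\text{ and empty otherwise.}\tag{4}$$

Let $O_n(S)$ be the set of chains $a_0\le\dots\le a_n$, and define a simplicial space by
$$\mathcal X_n=\operatorname{hocolim}_{(S,s)\in\Theta_P/X}O_n(S).$$
Each $O(S)$ is aspherical, so the realization $\|\mathcal X\|$ maps to $BX$ by a weak equivalence. Next put
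$$H_nX=\coprod_{x_0,\dots,x_n\in X_0}\ \prod_{c=1}^nBX(x_{c-1},x_c).$$
A $q$-simplex of $H_nX$ consists of $n$ chains $U_0^c\to\dots\to U_q^c$ in $\Theta_{\Omega P}$ and a globular map $[n](U_q^1,\dots,U_q^n)\to X$. So $H_n$ is familial. By (4), the projection $H_n(PS)\to O_n(S)$ is a weak equivalence. Lemma 2.2 gives weak equivalences
$$\mathcal X_n\longleftarrow\operatorname{hocolim}_{\Theta_P/X}H_n(PS)\longrightarrow H_nX ,$$
compatible with restriction to subintervals of $[n]$.

Hence $\mathcal X_0\simeq X_0$, the simplicial space $\mathcal X$ satisfies the Segal condition, and its mapping spaces are the $BX(x,y)$. The space $BX(x,y)$ is nonempty exactly when there is a 1-cell $x\to y$, so $\pi_0BX\cong\pi_0X$. The same result for $\Omega P$ shows that the homotopy category of $\mathcal X$ has hom sets $\pi_0X(x,y)$.

In this homotopy category, composition is induced by $*$, and the identities are the classes of the $1_x$. Indeed, by naturality it suffices to check this in the free algebras on two composable 1-cells and on a vertex. There the relevant hom sets are singletons by (4).

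If $X$ is a groupoid, the homotopy category of $\mathcal X$ is therefore a groupoid. For such a Segal space, the map
$$\mathcal X_1\to\mathcal X_0\times^h_{\|\mathcal X\|}\mathcal X_0$$
is a weak equivalence. This is Segal's delooping theorem [Se], in the form that groupoid objects in spaces are effective [Lu, Corollary 6.1.3.20]. Taking fibres over $(x,y)$ finishes the proof. ∎

*Proof of Theorem B.* For groupoids we use induction on $n$, for all contractible operads at once. Proposition 5.1 gives the cases $n=0$ and $n=1$; its proof shows that the second bijection respects composition. For $n\ge2$,
$$\pi_n(X,x)=\pi_{n-1}(X(x,x),1_x)\cong\pi_{n-1}(BX(x,x),1_x)\cong\pi_n(BX,x).$$
The last isomorphism is canonical, because $1_x$ lies in the identity component of the loop space and that component is a simple space.

Let $X$ be a model of a contractible extension $A$. Then $\underline X$ is an algebra over the contractible operad $\operatorname{Coend}(A)$. It is a groupoid, since inverses and cancellation cells exist in the representable models $D_n$. Now apply (3). ∎

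**Corollary 5.2.** *A weak equivalence of groupoids $f:X\to Y$ induces weak equivalences $X(x,y)\to Y(fx,fy)$.*

*Proof.* By Theorem B, $Bf$ is a weak equivalence, so it induces weak equivalences of path spaces. Apply Proposition 5.1, and then Theorem B for $\Omega P$. ∎

## 6. Cell attachments are homotopy pushouts

Let $C$ be a cellular theory, not necessarily contractible. An *attachment* is a pushout $X\to X'$ of $FG\to FG'$, where $G\subseteq G'$ are globular sets. No condition is imposed on the model $X$.

**Proposition 6.1.** *The functor $B$ sends the pushout square of every attachment to a homotopy pushout square.*

*Proof.* We replace $B$ by a smaller functor, with one cone for each instance of each generating operation.

Let $(C_k)$ be the defining tower, and put $\mathcal M_k=\mathrm{Mod}(C_k)$, with free functor $F_k$. We use the following description from [Bo, §§2–3]. These categories are locally finitely presentable, their filtered colimits are computed on globular sets, and $\mathrm{Mod}(C)=\lim\mathcal M_k$. Each filler $h:D_{n_h}\to S_h$ adjoined to $C_k$ determines an attachment $F_kS_h\to S_h^+$ of one $n_h$-cell in $\mathcal M_k$. An object of $\mathcal M_{k+1}$ is an object $X$ of $\mathcal M_k$ with a chosen extension $\hat x:S_h^+\to X$ of every $x:F_kS_h\to X$. Morphisms preserve the choices.

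Put $W_0X=|X|$. For $X\in\mathcal M_{k+1}$, let $W_{k+1}X$ be obtained from $W_kX$ by attaching, for each pair $(h,x)$, the cone on $W_kS_h^+$ along $W_k\hat x$. In each simplicial degree this adds a coproduct of functors $X\mapsto X(S_h)$. So each $W_k$ is familial, and so is $W=\bigcup_kW_k$ on $\mathrm{Mod}(C)$.

We prove the following statement by induction.

> $(*_k)$ Every attachment $X\to X'$ in $\mathcal M_k$ is injective on cells, and $W_kX\cup_{|G|}|G'|\to W_kX'$ is a weak equivalence.

It is clear for $k=0$. Taking $X=G=\varnothing$ in $(*_k)$ gives $|G'|\simeq W_kF_kG'$. In particular, $W_kF_kS$ is contractible for every scheme $S$.

*The inductive step.* Assume $(*_k)$, and consider an attachment $X\to X'$ in $\mathcal M_{k+1}$. We construct $X'$ in stages, as in [Ni, Bo]. Put $Y_{-1}=X$, and let $Y_0$ be the corresponding pushout in $\mathcal M_k$. For $r\ge0$, form $Y_{r+1}$ in $\mathcal M_k$ by gluing a copy of $S_h^+$ to $Y_r$ along each $x:F_kS_h\to Y_r$ that does not factor through $Y_{r-1}$.

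All the maps $Y_r\to Y_{r+1}$ are attachments, hence injective. Every map from $F_kS_h$ to their union has exactly one designated extension: the given one if it lands in $X$, and otherwise the one glued in when it first appears. With these choices, the union has the universal property of $X'$.

For $r\ge0$, let $M_r$ be $W_kY_r$ together with the cones for all $(h,x)$ such that $x$ lands in $Y_{r-1}$. Then $W_{k+1}X'=\bigcup_rM_r$. The map
$$W_{k+1}X\cup_{|G|}|G'|\to M_0$$
is obtained from the weak equivalence $W_kX\cup_{|G|}|G'|\to W_kY_0$ by attaching the same cones to both sides. So it is a weak equivalence.

To compare $M_r$ with $M_{r+1}$, take coproducts over the pairs $(h,x)$ used to form $Y_{r+1}$:
$$\begin{array}{ccccc}
\coprod|\partial D_{n_h}|&\to&\coprod W_kF_kS_h&\to&W_kY_r\\
\downarrow&&\downarrow&&\downarrow\\
\coprod|D_{n_h}|&\to&\coprod W_kS_h^+&\to&W_kY_{r+1}.
\end{array}$$
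By $(*_k)$, the left square and the outer rectangle are homotopy pushouts. Hence so is the right square. It follows that the map from $W_kY_r$ to the union of $W_kY_{r+1}$ with the new cones is a homotopy cobase change of
$$\coprod W_kF_kS_h\to\coprod\operatorname{Cone}(W_kS_h^+).$$
This is a coproduct of maps between contractible spaces, so it is a weak equivalence. Attaching the old cones to both sides shows that $M_r\to M_{r+1}$ is a weak equivalence. This proves $(*_{k+1})$.

*The limit.* For an attachment in $\mathrm{Mod}(C)$, let $X_k'$ be the corresponding pushout in $\mathcal M_k$. The colimit of $X_0'\to X_1'\to\cdots$ carries compatible $C_k$-structures for all $k$, and has the universal property of $X'$. Each $W_k$ preserves filtered colimits, so $WX'=\operatorname{colim}_kW_kX_k'$. Thus $WX\cup_{|G|}|G'|\to WX'$ is a weak equivalence.

As before, $|G|\simeq WFG$ for every $G$. So $W$ sends attachment squares to homotopy pushouts, and every $WFS$ is contractible. By Lemma 2.2, both natural maps
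$$BX\longleftarrow\operatorname{hocolim}_{C/X}WFS\longrightarrow WX$$
are weak equivalences. The proposition follows. ∎

## 7. Proof of Theorem C

Call a model *cellular* if it is built from $\varnothing$ by a transfinite sequence of pushouts of the maps $F\partial D_n\to FD_n$.

### Part (1)

The $n$-cells of $\Pi Y$ are the maps from the $n$-ball to $Y$. The model $\Pi Y$ is a groupoid, because the required cells exist when $Y$ is a ball. Iterated identities of a point are constant maps, by naturality. Hence $\pi_n(\Pi Y,y)=\pi_n(Y,y)$ as sets, and $\Pi$ preserves and reflects weak equivalences.

Put $VX=\operatorname{hocolim}_{(S,s)\in C/X}\rho S$. There are a natural weak equivalence $VX\to BX$ and a natural map $\varepsilon_X:VX\to\rho X$.

*The map $\varepsilon_X$ is a weak equivalence for cellular $X$.* This is clear for $X=\varnothing$. It holds for $X=FD_n$, since both sides are contractible. Both functors send cell attachments to homotopy pushouts; for $V$ this is Proposition 6.1. Both send transfinite composites of attachments to homotopy colimits. The claim follows first for $F\partial D_n$, by induction on $n$, and then for all cellular $X$.

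Let $c_Y:V\Pi Y\to Y$ be $\varepsilon_{\Pi Y}$ followed by the counit. If $\eta$ denotes the unit, then
$$c_{\rho X}\circ V\eta_X=\varepsilon_X.\tag{5}$$

*The map $c_Y$ is a weak equivalence for every space $Y$.* It is bijective on components by Theorem B. For $n\ge1$, Theorem B gives a natural self-map
$$\pi_n(Y,y)=\pi_n(\Pi Y,y)\cong\pi_n(V\Pi Y,y)\xrightarrow{\ c_Y\ }\pi_n(Y,y).$$
By naturality, this map is multiplication by an integer $d$, namely its value on the identity of $S^n$. Apply (5) to the cellular model $X=F\partial D_{n+1}$, for which $\rho X=S^n$. It shows that the map is surjective for $Y=S^n$. So $d=\pm1$, which proves the claim.

By (5) and Theorem B, $\eta_X$ is now a weak equivalence for every cellular groupoid $X$.

The small object argument gives a functorial trivial fibration $QX\to X$ with $QX$ cellular. If $X$ is a groupoid, then so is $QX$, by lifting inverses and cancellation cells. The map $QX\to X$ is then a weak equivalence, since trivial fibrations are bijective on components and induce trivial fibrations on homs. We obtain natural weak equivalences
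$$X\leftarrow QX\to\Pi\rho QX\leftarrow\Pi VQX\to\Pi VX,\qquad V\Pi Y\to Y .$$
Both $\Pi$ and $V\simeq B$ preserve weak equivalences, so they induce inverse equivalences of homotopy categories. ∎

### Part (2)

Let $\mathcal I$ and $\mathcal J$ be the proposed generating cofibrations and trivial cofibrations. We check the conditions of the recognition theorem [Ho, Theorem 2.1.19]. The category is locally finitely presentable. By Theorem B, weak equivalences satisfy two-out-of-three and are closed under retracts.

Each map of $\mathcal J$ is a relative $\mathcal I$-cell complex. Since $BFD_n$ is contractible for all $n$, Proposition 6.1 and Theorem B show that every pushout of a map of $\mathcal J$ is a weak equivalence. So is every transfinite composite of such pushouts, because $B$ preserves filtered colimits.

An $\mathcal I$-injective map is $\mathcal J$-injective, and we saw above that it is a weak equivalence. Conversely, let $f:X\to Y$ be a $\mathcal J$-injective weak equivalence. Take $\beta:\partial D_n\to X$ and an $n$-cell $y$ with boundary $f\beta$. Apply Corollary 5.2 $n$ times and use surjectivity on components. This gives an $n$-cell $x$ with boundary $\beta$ and an $(n+1)$-cell $fx\to y$. Lift the latter to a cell $x\to x'$. Then $x'$ has boundary $\beta$ and $fx'=y$. So $f$ is $\mathcal I$-injective, and the model structure exists.

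Identity cells show that every object is fibrant, so the structure is right proper. By Proposition 6.1 and Theorem B, weak equivalences are stable under pushout along attachments. Passing to transfinite composites and retracts gives left properness.

Finally, $\rho$ sends $\mathcal I$ to cofibrations and $\mathcal J$ to trivial cofibrations of spaces. Its right adjoint $\Pi$ preserves and reflects weak equivalences. The unit is a weak equivalence on cellular objects, hence on their retracts, which are the cofibrant objects. Therefore $(\rho,\Pi)$ is a Quillen equivalence. ∎
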